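\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\D{\mathcal{D}}
\newcommand\UU{\mathcal{U}}
\newcommand\sss{\mathcal{S}}
\newcommand\one{\mathbf{1}}
\newcommand\cPi{\overline{\Pi}}
\newcommand\norm[1]{\left\lVert#1\right\rVert}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ev}{ev}

\numberwithin{equation}{section}

\begin{document}

\title[Levin's problem and a Tauberian theorem of Wiener type]{Levin's problem and a multidimensional Tauberian theorem of Wiener type for Laplace transforms}
\author{Claude}
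\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the functions on the orthant $[0,\infty)^n$ whose translates into the orthant span a dense subspace of $L^1$, assuming only that they have a finite moment of some positive order. For such functions this solves, in every dimension, a problem of B.~Ya.~Levin. The corresponding problem for the uniform norm is solved with no additional assumption. We deduce Tauberian theorems of Wiener type for functions and tempered distributions. We also show that Nyman's one-dimensional criterion holds verbatim in several variables for kernels with decay $e^{-c|t|^{\beta}}$ exactly when $\beta\geq 1/2$.
\end{abstract}

\maketitle

\section{Introduction}

In 1950, Nyman \cite{Nyman} found the counterpart of Wiener's Tauberian theorem for the Laplace transform (see also \cite{G-L}). The right translates of $f\in L^1[0,\infty)$ span a dense subspace of $L^1[0,\infty)$ if and only if the Laplace transform of $f$ has no zeros in the closed right half-plane and $0\in\supp f$. Weighted versions are studied in \cite{B-H}, and theorems of Wiener type for generalized functions in \cite{D-Z}. In several variables, Tauberian theorems of Hardy-Littlewood type on cones were developed by Vladimirov, Drozhzhinov, and Zav'yalov \cite{V-D-Z}, and were extended to Gelfand-Shilov ultradistributions by Neyt and Vindas \cite{N-V}. The underlying convergence criterion \cite[Corollary 3.2]{N-V} combines a boundedness hypothesis with the completeness of the exponentials. A theory of Wiener type has to decide which kernels, together with their translates, can take the place of the exponentials.

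For the quarter-plane, this question was raised by Levin in the late 1950s (see \cite{Levin,H-Duke}): describe the \emph{cyclic} functions in $L^1([0,\infty)^2)$, that is, those whose translates by vectors of $[0,\infty)^2$ span a dense subspace. The closest earlier work is that of Hedenmalm \cite{H-TAMS,H-Duke}; see also Strouse \cite{Strouse}. Nyman's two conditions no longer suffice, because the half-planes lying in the boundary of the tube domain produce further obstructions. The known sufficient conditions, on the other hand, limit the speed at which the Laplace transform may tend to zero at infinity. For the uniform norm, a full answer is given in \cite{H-TAMS} for functions of the bidisc algebra whose zeros lie in a single face $\{1\}\times\overline{\mathbb{D}}$. Laplace transforms correspond to functions vanishing on two intersecting faces. To our knowledge, no necessary and sufficient condition has been available for them, even if $f$ is a Schwartz function. We refer to \cite{Nikolski} for a recent survey of related cyclicity problems on polydiscs.

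In this article we give such a condition in every dimension. We prove in Section \ref{s:main} that an integrable function $f$ on $[0,\infty)^n$ with $\int|t|^{\varepsilon}|f(t)|dt<\infty$ for some $\varepsilon>0$ is cyclic if and only if \emph{its Laplace transform has no zeros in the closed tube, and the origin belongs to the support of $f$ and of each of its partial Fourier transforms}. No lower bound on the Laplace transform is assumed. The same proof covers polynomial weights, and it settles the problem for the uniform norm with no regularity hypothesis at all. Section \ref{s:taub} contains the resulting Tauberian theorem. In Section \ref{s:GS} we show that the partial Fourier transforms can be left out when $f$ satisfies Carleman's moment condition, and that this is sharp on the Gelfand-Shilov scale. By a linear change of variables, the results apply to all simplicial cones, and so to all solid convex acute cones in the plane. We do not treat other cones, nor cyclicity in $L^1$ of functions with no moment of positive order.

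\section{Preliminaries}\label{s:prel}

We write $\Gamma=[0,\infty)^n$, $\Pi=\{z\in\C:\re z>0\}$, and $[k]=\{1,\dots,k\}$. If $S\subseteq[n]$, then $S^c=[n]\setminus S$, $z_S=(z_j)_{j\in S}$, and $\one_S\in\R^n$ is the indicator vector of $S$. The symbol $\one$ stands for $(1,\dots,1)$ in any dimension.

\subsection{Algebras of Laplace transforms}
For $s\geq0$, let $L^1_s(\Gamma)$ be the convolution algebra of functions on $\Gamma$, extended by zero to $\R^n$, with norm $\int|f(t)|(1+|t|)^s dt$. The algebras of measures $M_s(\Gamma)$ and $M_s(\R^n)$ are defined in the same way. We normalize the Laplace transform as
\[
\widehat f(z)=\int_\Gamma e^{-z\cdot t}f(t)\,dt,\qquad z\in\cPi^n .
\]
Let $\UU$ be the algebra of bounded continuous functions on $\cPi^n$ that are holomorphic in $\Pi^n$, with the supremum norm, and let $\UU_0$ be the ideal of those vanishing at infinity. If some variables of a function in $\UU$ are frozen at points of $\cPi$, it stays holomorphic in the others. \emph{Zero-free} always means without zeros in $\cPi^n$. We put $E(z)=\prod_{j=1}^n(1+z_j)^{-1}$.

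We treat two cases at once. In each of them $\A$ is a Banach algebra of functions on $\cPi^n$, $\A_0$ is a closed ideal of $\A$, and $\widetilde\A$ is a Banach algebra of functions on $i\R^n$.
\begin{description}
\item[(W)] $\A_0$, $\A$, and $\widetilde \A$ consist of the transforms of $L^1_s(\Gamma)$, $M_s(\Gamma)$, and $M_s(\R^n)$, with the transported norms.
\item[(U)] $\A_0=\UU_0$, $\A=\UU$, and $\widetilde\A$ is the algebra of bounded continuous functions. Here we set $s=0$.
\end{description}
In both cases
\begin{equation}\label{eq:boundary}
\A=\{a\in\UU:\ a|_{i\R^n}\in\widetilde\A\},\qquad \norm{a}_{\A}=\norm{a|_{i\R^n}}_{\widetilde\A}.
\end{equation}
For (U) this is the Phragm\'en-Lindel\"of principle. For (W) it follows by applying the Paley-Wiener theorem to $aE$. If $\re\lambda\neq0$, then $(\lambda-z_j)^{-1}$ is an element of $\widetilde\A$ that depends holomorphically on $\lambda$, and
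\begin{equation}\label{eq:resolvent}
\norm{(\lambda-z_j)^{-1}}_{\widetilde\A}\leq C\left(1+|\re\lambda|^{-1}\right)^{s+1}.
\end{equation}
Let $a\in\A$. By \eqref{eq:boundary}, $a/(\lambda-z_j)\in\A$ if $\re\lambda<0$, and also if $\re\lambda>0$ and $a$ vanishes for $z_j=\lambda$. The ideal
\[
\D=\{G\in\A_0:\ z^\alpha G\in\A_0\text{ for all }\alpha\in\N^n\}
\]
is dense in $\A_0$, as one sees by multiplying with the transforms of a smooth approximate identity supported in $\Gamma$.

We call $F\in\A_0$ \emph{cyclic} if $F\A_0$ is dense in $\A_0$. In case (W), the closure of $f\ast L^1_s(\Gamma)$ is the closed span of the translates $f(\cdot-x)$, $x\in\Gamma$, so this agrees with the terminology of the introduction.

\subsection{Functions with positive real part}
Let $h$ be holomorphic in $\Pi$ with $\re h\geq0$. By the Herglotz representation, there is a real number $a\geq0$ such that, as $R\to\infty$,
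\begin{equation}\label{eq:herglotz}
\frac{h(R)}{R}\to a,\qquad \frac{\re h(R)}{R}\searrow a,\qquad\text{and}\qquad \re h(\zeta)\geq a\re\zeta\quad(\zeta\in\Pi).
\end{equation}
We also need the following form of Harnack's inequality. If $u\geq0$ is pluriharmonic in $\Pi^m$, then
\begin{equation}\label{eq:harnack}
u(z)\leq u(w)\max_{j}H(z_j,w_j),\qquad\text{where}\quad H(\lambda,\mu)=\frac{|\lambda+\overline\mu|^2}{\re\lambda\,\re\mu}.
\end{equation}
Indeed, put $\varrho=\max_j|z_j-w_j|/|z_j+\overline{w}_j|$. There is a holomorphic map of the unit disc into $\Pi^m$ sending $0$ to $w$ and $\varrho$ to $z$, and $(1+\varrho)/(1-\varrho)\leq4/(1-\varrho^2)=\max_jH(z_j,w_j)$.

\section{Laplace transform characterization of cyclic functions}\label{s:main}

For $f\in L^1(\Gamma)$, a non-empty set $S\subseteq[n]$, and $\xi\in\R^n$, we consider the partial Fourier transform
\[
f_{S,\xi}(t_S)=\int f(t)e^{-i\xi\cdot t}\,dt_{S^c}.
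\]
It is an integrable function on $[0,\infty)^S$ whose support does not depend on $\xi_S$. For $S=[n]$ there is no integration, and the support is that of $f$. The next two theorems are the main results of the article.

\begin{theorem}\label{t:W}
Let $s\geq0$ and let $f\in L^1_{s+\varepsilon}(\Gamma)$ for some $\varepsilon>0$. The translates $f(\cdot-x)$, $x\in\Gamma$, span a dense subspace of $L^1_s(\Gamma)$ if and only if
\begin{enumerate}[(i)]
\item $\widehat f(z)\neq0$ for all $z\in\cPi^n$, and
\item $0\in\supp f_{S,\xi}$ for every non-empty $S\subseteq[n]$ and every $\xi\in\R^n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:U}
A function $F\in\UU_0$ generates a dense ideal of $\UU_0$ if and only if it is zero-free and
\begin{equation}\label{eq:ray}
\lim_{R\to\infty}\frac{\log|F(i\xi+R\one_S)|}{R}=0
\end{equation}
for every non-empty $S\subseteq[n]$ and every $\xi\in\R^n$.
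\end{theorem}

In Levin's case $n=2$, the criterion says that $\widehat f$ is zero-free, that $0\in\supp f$, and that $\widehat f(\cdot,i\xi)$ and $\widehat f(i\xi,\cdot)$ are outer functions for all real $\xi$. Under the Cayley transform, $\UU_0$ becomes the ideal of the polydisc algebra consisting of the functions that vanish on all $n$ faces $\{w_j=1\}$.

The two theorems will be proved together, after five lemmas. The first one relates (ii) to \eqref{eq:ray}.

\begin{lemma}\label{l:ray}
Let $F\in\UU$ be zero-free with $|F|\leq1$, put $u=-\log|F|$, and let $S\subseteq[n]$ be non-empty.
\begin{enumerate}[(a)]
\item If \eqref{eq:ray} fails at $\xi$, there is $a>0$ such that $|F(i\xi'+\zeta\one_S)|\leq e^{-a\re\zeta}$ for all $\zeta\in\Pi$ and all $\xi'\in\R^n$ with $\xi'_{S^c}=\xi_{S^c}$.
\item If $F=\widehat f$ with $f\in L^1(\Gamma)$, then \eqref{eq:ray} holds at $\xi$ if and only if $0\in\supp f_{S,\xi}$.
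\item Write $z=(z_S,z_{S^c})$. If \eqref{eq:ray} holds for all $\xi$, then $u(R\one,w)=o(R)$ uniformly for $w$ in compact subsets of $\cPi^{S^c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:herglotz}, the limit $a(\xi')=\lim u(i\xi'+R\one_S)/R$ exists, and $u(i\xi'+\zeta\one_S)\geq a(\xi')\re\zeta$. Inequality \eqref{eq:harnack} in the variables $z_S$ gives $a(\xi')\geq a(\xi)/4>0$.

(b) If $0\notin\supp f_{S,\xi}$, then $F(i\xi+R\one_S)$ decays exponentially. Conversely, suppose that \eqref{eq:ray} fails. By (a), the Fourier transform of $e^{-R\one\cdot t}f_{S,\xi}(t)$ is bounded by $e^{-aR}$. Let $\theta$ be a test function on $\R^S$ supported in $\{\one\cdot t<a/2\}$. The Fourier transform of $e^{R\one\cdot t}\theta(t)$ has $L^1$ norm $O(R^{n+1}e^{aR/2})$. Parseval's formula and the limit $R\to\infty$ give $\int f_{S,\xi}\theta=0$.

(c) The continuous functions $w\mapsto u(R\one,w)/R$ decrease to a limit $a(w)$. By Dini's theorem, it is enough to show that $a(w)=0$ for each $w$. Write $w=(w',w'')$, where the coordinates of $w'$ lie in $\Pi$ and those of $w''$ in $i\R$, and let $h$ be a continuous branch of $-\log F$. The holomorphic functions $z'\mapsto h(R\one,z',w'')/R$ have non-negative real part, and by \eqref{eq:herglotz} they converge pointwise to $a(z',w'')$. By normality this real-valued limit is holomorphic, and hence constant. Thus $u(R\one,z',w'')\geq a(w)R$ for all $R$ and $z'$. Letting $z'\to0$ and using \eqref{eq:ray}, we get $a(w)=0$.
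\end{proof}

From now on we fix $0<\varepsilon\leq1$. For $J\subseteq[n]$, let $\B_J$ be the set of all zero-free $b\in\UU$ that depend only on $z_J$ and satisfy
\[
|b(z)|\leq\prod_{j\in J}|1+z_j|^{-1}.
\]
In case (W) we require in addition that $b$ be the Laplace transform of a function of norm at most $1$ in $L^1_{s+\varepsilon}([0,\infty)^J)$. The set $\B_\emptyset$ consists of the constants with $0<|b|\leq1$. Each $\B_J$ lies in the unit ball of $\A$ and is closed under products. If the variables $z_{J^c}$ of $F\in\B_{[n]}$ are frozen at a point of $\cPi^{J^c}$, one obtains an element of $\B_J$, which depends continuously on that point in the norm of $\A$.

The moment hypothesis is used only in the next two lemmas. The first of them relies on Dixmier's functional calculus \cite{Dixmier}.

\begin{lemma}\label{l:division}
There are an integer $\nu_0\geq2$ and a constant $C$ with the following property. If $a,b\in\B_J$ and $|a|\leq|b|$, then $a^{\nu_0}/b\in\A$ and $\norm{a^{\nu_0}/b}\leq C$. On the set of such pairs, the map $(a,b)\mapsto a^{\nu_0}/b$ is continuous for the norm of $\A$.
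\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. On $\C^2=\R^4$ put
\[
\Psi(\alpha,\beta)=\chi(|\alpha|/|\beta|)\,\chi(|\beta|)\,\alpha^{\nu_0}/\beta,\qquad\Psi(\alpha,0)=0 .
\]
This function has compact support, is smooth off the origin, and is homogeneous of degree $\nu_0-1$ near the origin. So it is of class $C^{\nu_0-2}$. We have $a^{\nu_0}/b=\Psi(a,b)\in\UU$, which settles case (U) and the case $J=\emptyset$.

In case (W), for $\tau\in\R^4$ consider the real function
\[
v_\tau=\tau_1\re a+\tau_2\im a+\tau_3\re b+\tau_4\im b
\]
on $i\R^J$. It is the Fourier transform of a function $g$ on $\R^J$ whose norms in $L^1_{s+\varepsilon}$ and $L^2$ are $O(|\tau|)$. Let $A=(1+|\tau|)^{1/\varepsilon}$ and write $v_\tau=v'+v''$, where $v'$ is the transform of the restriction of $g$ to $\{|t|\leq A\}$. Then $\norm{v''}_{\widetilde\A}=O(1)$. The function $v'$ is real, and its derivatives of order $l$ are $O(|\tau|A^l)$ both in $L^2$ and in $L^\infty$. Fix an integer $k>s+n/2$. By the chain rule, $e^{iv'}-1$ has norm $O((1+|\tau|)^kA^k)$ in the Sobolev space $H^k(\R^J)$, which embeds in $\widetilde\A$ by the Cauchy-Schwarz inequality. Therefore
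\[
\norm{e^{iv_\tau}}_{\widetilde\A}\leq C(1+|\tau|)^{k+k/\varepsilon},
\]
with $C$ independent of $a$ and $b$. Choose $\nu_0>k+k/\varepsilon+6$. Fourier inversion gives
\[
\Psi(a,b)=(2\pi)^{-4}\int_{\R^4}\mathcal{F}\Psi(\tau)\,e^{iv_\tau}\,d\tau\qquad\text{on } i\R^n,
\]
and the integral converges absolutely in $\widetilde\A$. The assertions follow from \eqref{eq:boundary} and dominated convergence.
\end{proof}

Fix $F\in\B_{[n]}$, and let $X$ be the space of all functionals $\ell\in\A_0'$ that vanish on $F\A_0$. By the Hahn-Banach theorem, $F$ is cyclic if and only if $X=\{0\}$. The algebra $\A$ acts on $X$ by $(a\ell)(G)=\ell(aG)$, and $F$ acts as zero. For $J\subseteq[n]$ and $r>0$, let $X_{J,r}$ be the Banach space of those $\ell\in X$ for which
\[
\norm{\ell}_{J,r}=\sup\left\{r^{-|\alpha|}|\ell(z_J^\alpha G)|:\ \alpha\in\N^J,\ G\in\D,\ \norm{G}\leq1\right\}<\infty .
\]
Thus $X_{\emptyset,r}=X$ and $\norm{a\ell}_{J,r}\leq\norm{a}\norm{\ell}_{J,r}$. For $j\in J$, the formula $(Z_j\ell)(G)=\ell(z_jG)$, $G\in\D$, defines an operator on $X_{J,r}$ of norm at most $r$. These operators commute with each other and with the action of $\A$. If $\re\lambda<0$, the action of $(\lambda-z_j)^{-1}$ is inverse to $\lambda-Z_j$. So the spectrum of $Z_j$ lies in the half-disc
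\[
D_r=\{z\in\cPi:\ |z|\leq r\}.
\]

\begin{lemma}\label{l:inversion}
Given $J$ and $r$, there are constants $C$ and $M$ such that every $b\in\B_J$ acts invertibly on $X_{J,r}$, with an inverse of norm at most $C\kappa^{-M}$. Here $\kappa$ is the minimum of $|b|$ on $D_{2r+3}^J$.
\end{lemma}

\begin{proof}
We may assume that $J\neq\emptyset$. If $a$ is holomorphic near $D_r^J$, define $a(Z)$ by the iterated Cauchy integral in the resolvents of the $Z_j$. This calculus is multiplicative. For $0<\rho\leq1/2$ write $a_\rho(z)=a(z+\rho\one)$. Suppose that $a$ is constant, or belongs to the algebra $\A_0$ formed with some of the variables $z_j$, $j\in J$. Then
\begin{equation}\label{eq:consistent}
a_\rho(Z)\ell=a_\rho\ell,\qquad\ell\in X_{J,r}.
\end{equation}
Indeed, this holds for polynomials in the functions $(1+z_j)^{-1}$, and both sides are continuous in $a$ for the norm of $\A$. Such polynomials approximate $a$. In case (U) this is the density of polynomials in the polydisc algebra, and in case (W) it is the completeness of the functions $t^\alpha e^{-\one\cdot t}$ in $L^1_s$.

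\emph{Case} (W). We use a device going back to Cohen \cite{Cohen}. Integrate in each variable over the boundary of the rectangle $[-\rho/2,r+1]+i[-r-1,r+1]$. The resolvents are $O(\rho^{-s-1})$ there by \eqref{eq:resolvent}, and $|b_\rho|\geq\kappa$. Hence
\[
\norm{b_\rho(Z)^{-k}}\leq C\rho^{-n(s+1)}\kappa^{-k},\qquad k\geq1,
\]
with $C$ independent of $k$. Since $1-e^{-\rho\one\cdot t}\leq n\rho^\varepsilon|t|^\varepsilon$, we have $\norm{b-b_\rho}\leq n\rho^\varepsilon$. Take $\rho=(\kappa/(2n))^{1/\varepsilon}$. The series $\sum_{k\geq0}(b_\rho-b)^kb_\rho(Z)^{-k-1}$ then converges to an inverse of $b$, of norm at most $2C\rho^{-n(s+1)}/\kappa$.

\emph{Case} (U). Take $\chi\in C_c^\infty(\C)$ supported in $\{|z|<r+3\}$ and equal to $1$ near $\{|z|\leq r+2\}$. For $q$ continuous on $\cPi$ and holomorphic in $\Pi$, set
\[
Vq(z)=\frac1\pi\int_\Pi\frac{q(\zeta)\,\overline\partial\chi(\zeta)}{z-\zeta}\,dA(\zeta),\qquad Wq=\chi q-Vq,
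\]
where $dA$ is area measure. The function $Vq$ is holomorphic near $\{|z|\leq r+2\}$. The function $Wq$ is continuous on $\cPi$, holomorphic in $\Pi$, and $O(1/|z|)$ at infinity. Both are bounded by $C\sup_{D_{r+3}}|q|$, and their sum is $q$ on $D_{r+2}$.

Apply this splitting to $1/b$ in each variable, and expand in Taylor series in the variables to which $V$ was applied. This gives
\[
\frac1b=\sum_{T\subseteq J}\ \sum_{\alpha\in\N^{J\setminus T}}z^\alpha q_{T,\alpha}(z_T)\quad\text{on }D_{r+1}^J,\qquad\norm{q_{T,\alpha}}\leq\frac{C}{\kappa}(r+2)^{-|\alpha|},
\]
with functions $q_{T,\alpha}$ to which \eqref{eq:consistent} applies. After the shift by $\rho\one$, the series converges uniformly near $D_r^J$. Since $\norm{Z_j+\rho}\leq r+1$, we obtain $\norm{b_\rho(Z)^{-1}}\leq C'/\kappa$ with $C'$ independent of $\rho$. Finally, $\norm{b-b_\rho}\to0$ as $\rho\to0$, so $b$ has an inverse of norm at most $2C'/\kappa$.
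\end{proof}

Our plan is to prove that $X_{J,r}=\{0\}$ by descending induction on $|J|$. As in the one-dimensional method of Carleman and Nyman (cf. \cite{Domar,H-TAMS}), we integrate over a large contour, with a damping factor at the points where it crosses the imaginary axis. The new difficulty is that $1/F$ is not controlled when one variable lies on the contour and the others range over $\cPi$. We get around it with a map $\varphi$ that sends the interior of the contour into $\Pi$, while moving the right half of the contour by a bounded hyperbolic distance.

For $R\geq2$, let $L$ be the open quadrilateral with vertices $R$, $iR$, $-1$, $-iR$, and put $L^*=\overline L\setminus\{\pm iR\}$. Let $\gamma_+$ and $\gamma_-$ be the parts of $\partial L$ on which $\re\lambda>0$ and $\re\lambda<0$, respectively. We orient $\gamma=\gamma_+\cup\gamma_-$ positively. On $L^*$ we define
\[
\varphi(\lambda)=R+\lambda+\frac{\lambda^2}{R},\qquad
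\psi(\lambda)=4\lambda-\frac{R\lambda^2}{R^2+\lambda^2},\qquad
p(\lambda)=\re\left(1+\frac{\lambda^2}{R^2}\right).
\]

\begin{lemma}\label{l:kite}
On $L^*$ we have $0<p\leq2$, $\re\varphi>0$, and
\begin{equation}\label{eq:kite1}
H(\varphi(\lambda),R)\leq\frac{32}{p(\lambda)},\qquad\re\psi(\lambda)\geq R\left(\frac1{2p(\lambda)}-1\right)_+-7 .
\end{equation}
On $\gamma_+$ we have
\begin{equation}\label{eq:kite2}
H(\lambda,\varphi(\lambda))\leq7,\qquad\re\psi(\lambda)\geq R\left(\frac1{4p(\lambda)}+\frac13\right).
\end{equation}
Moreover, $|\re\lambda|\geq p(\lambda)/3$ on $\gamma$.
\end{lemma}

\begin{proof}
Write $\lambda/R=\zeta=x+iy$, so that $|x|+|y|\leq1$, $|y|<1$, and $x\geq-1/R$. Then $p=1+x^2-y^2$ is positive and $2|x|\leq p\leq1+|x|$, with $p=2x$ on $\gamma_+$. Hence $\re\varphi=R(p+x)\geq Rp/2$. As $|\varphi|\leq3R$, the first bound in \eqref{eq:kite1} follows. On $\gamma_+$ we have $\re\varphi=3Rx$ and $\varphi+\overline\lambda=Rx(4+2iy)$, whence $H(\lambda,\varphi(\lambda))\leq20/3$.

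Next, $\re\psi=R(4x+q-1)$, where
\[
q=\re\frac1{1+\zeta^2}=\frac{p}{p^2+4x^2y^2}\geq\frac1{p+2|x|}\geq\max\left\{\frac1{2p},\,1-3|x|\right\}.
\]
Together with $x\geq-1/R$, this gives the second bound in \eqref{eq:kite1}. On $\gamma_+$,
\[
4x+q-1\geq2p+\frac1{2p}-1\geq\frac1{4p}+\sqrt2-1 .
\]
Finally, $\re\lambda=Rp/2$ on $\gamma_+$, while $|\re\lambda|=1-|y|\geq p/3$ on $\gamma_-$.
\end{proof}

We now construct the numerators of our integral kernels. Fix $1\leq m\leq n$ and put $\nu=7\nu_0$. For $T\subseteq[m]$, let $\Lambda_T$ be the set of all $\lambda\in(L^*)^m$ with $\lambda_j\in\gamma$ for $j\in[m]\setminus T$. For $\lambda\in\Lambda_T$ define $F_T(\lambda)\in\A$ by
\[
F_T(\lambda)(z)=F\big((\varphi(\lambda_j))_{j\in T},\,z_{T^c}\big)^{\nu^{|T|}}.
\]
In particular, $F_\emptyset=F$. If $\lambda_j\in\gamma_+$ for all $j\in U$, we write $\ev_U$ for the substitution $z_j=\lambda_j$, $j\in U$.

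\begin{lemma}\label{l:kernel}
There are continuous maps $c_T:\Lambda_T\to\A$, $T\subseteq[m]$, with $c_{[m]}=1$ and with norms bounded independently of $R$, such that the products $N_T=c_TF_T$ have the following properties.
\begin{enumerate}[(a)]
\item If $j\in T$, then $N_T$ is independent of $z_j$ and holomorphic in $\lambda_j\in L$.
\item If $j\in[m]\setminus T$ and $\lambda_j\in\gamma_-$, then $N_T=0$.
\item If $j\in[m]\setminus T$ and $\lambda_j\in\gamma_+$, then $\ev_{\{j\}}N_T=-N_{T\cup\{j\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use descending induction on $|T|$. Let $T\neq[m]$. If $\lambda_j\in\gamma_-$ for some $j\in[m]\setminus T$, put $c_T=0$. Otherwise put
\begin{equation}\label{eq:recursion}
c_T=-\sum_{\emptyset\neq U\subseteq[m]\setminus T}\frac{N_{T\cup U}}{\ev_UF_T}.
\end{equation}
The term with index $U$ equals $c_{T\cup U}\,(a^{\nu^{|U|}}/b)^{\nu^{|T|}}$, where
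\[
a=F\big((\varphi(\lambda_j))_{j\in T},(\varphi(\lambda_j))_{j\in U},\,\cdot\,\big),\qquad
b=F\big((\varphi(\lambda_j))_{j\in T},(\lambda_j)_{j\in U},\,\cdot\,\big)
\]
belong to $\B_{(T\cup U)^c}$. Apply \eqref{eq:harnack} to $-\log|F|$ in the variables $z_U$, the other ones being frozen in $\cPi$. By \eqref{eq:kite2}, we get $|a|^7\leq|b|$ on all of $\cPi^n$. Lemma \ref{l:division} shows that $a^\nu/b$ belongs to $\A$, depends continuously on $\lambda$, and has norm bounded independently of $R$ and $\lambda$. The same is then true of $c_T$. Holomorphy in $\lambda_j$, $j\in T$, is clear for each fixed $z$, and it holds in norm by Morera's theorem. So (a) and (b) are satisfied.

In (c), both sides vanish if $\lambda_i\in\gamma_-$ for some $i\in[m]\setminus T$. Otherwise, apply $\ev_{\{j\}}$ to \eqref{eq:recursion}. If $j\notin U$, the induction hypothesis turns the term with index $U$ into $-N_{T\cup U\cup\{j\}}/\ev_{U\cup\{j\}}F_T$. This cancels the term with index $U\cup\{j\}$, which is independent of $z_j$. Only the term with index $\{j\}$ survives. Thus $\ev_{\{j\}}c_T=-N_{T\cup\{j\}}/\ev_{\{j\}}F_T$, which is (c).
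\end{proof}

\begin{proof}[Proof of Theorems \ref{t:W} and \ref{t:U}]
In case (W) put $F=\widehat f$. We may assume that $|F|\leq1$. By Lemma \ref{l:ray}(b), in both cases we have to show that $F$ is cyclic if and only if it is zero-free and satisfies \eqref{eq:ray} for all $S$ and $\xi$.

A cyclic $F$ is zero-free, since point evaluations are non-zero continuous functionals on $\A_0$. Suppose that $F$ is zero-free and that \eqref{eq:ray} fails. By Lemma \ref{l:ray}(a) and the Phragm\'en-Lindel\"of principle, every $G\in F\A_0$ satisfies $|G(i\xi+\zeta\one_S)|\leq\norm{G}e^{-a\re\zeta}$ on $\Pi$. This inequality passes to the closure of $F\A_0$ and is false for $E$. So $F$ is not cyclic.

For the converse, we replace $F$ by $cEF$ with a small $c>0$. This preserves the hypotheses and can only make the ideal smaller, so we may assume that $F\in\B_{[n]}$. We prove, by descending induction on $|J|$, that
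\begin{equation}\label{eq:goal}
X_{J,r}=\{0\}\qquad\text{for all }r>0.
\end{equation}
The case $J=\emptyset$ is what we want. For $J=[n]$, the function $F$ acts on $X_{J,r}$ both as zero and, by Lemma \ref{l:inversion}, invertibly, so \eqref{eq:goal} holds.

Now let $J\neq[n]$ and assume \eqref{eq:goal} for all larger sets. After renumbering the variables, $J=\{m+1,\dots,n\}$ with $m\geq1$. Fix $r>0$, $\ell\in X_{J,r}$, and $\delta>0$. For $\lambda\in(L^*)^m$ put
\[
P(\lambda)=\sum_{j=1}^m\frac1{p(\lambda_j)}\geq\frac12 .
\]

\emph{Step 1: an integral identity.} In this step $R$ is fixed. For $\lambda\in\gamma^m$ define
\begin{align*}
\Phi_k(\lambda)&=\prod_{j\leq k}(\lambda_j-z_j)^{-1}\sum_{T\subseteq[k]}N_T(\lambda),&&0\leq k\leq m,\\
\Theta_k(\lambda)&=\prod_{j<k}(\lambda_j-z_j)^{-1}\sum_{T\subseteq[k-1]}N_{T\cup\{k\}}(\lambda),&&1\leq k\leq m.
\end{align*}
In $\Theta_k$ we also allow $\lambda_k\in L^*$. Suppose that $\lambda_j-z_j$ occurs in one of these products and that $\lambda_j\in\gamma_+$. Then the corresponding sum vanishes for $z_j=\lambda_j$, because its terms cancel in pairs by (a) and (c) of Lemma \ref{l:kernel}. Hence, by \eqref{eq:boundary}, \eqref{eq:resolvent}, and Lemma \ref{l:kite}, the maps $\Phi_k$ and $\Theta_k$ take values in $\A$, are continuous, and satisfy
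\begin{equation}\label{eq:Phibound}
\norm{\Phi_k(\lambda)},\ \norm{\Theta_k(\lambda)}\leq CP(\lambda)^{n(s+1)}
\end{equation}
with $C$ independent of $R$. Moreover, $\Theta_k$ is holomorphic in $\lambda_k\in L$, and
\begin{equation}\label{eq:Phirec}
(\lambda_k-z_k)\Phi_k=\Phi_{k-1}+\Theta_k .
\end{equation}

Let $\mathcal V$ be the class of continuous maps $v:(L^*)^m\to X_{J,r}$ that are holomorphic on $L$ in each variable and satisfy $\norm{v(\lambda)}_{J,r}=O(P(\lambda)^{-l})$ for every $l$. We claim that, for $0\leq k\leq m$, $v\in\mathcal V$, and $\lambda_{k+1},\dots,\lambda_m\in\gamma$,
\begin{equation}\label{eq:identity}
I_k(v):=\int_{\gamma^k}\Phi_k(\lambda)v(\lambda)\,d\lambda_1\cdots d\lambda_k=0 .
\end{equation}
The integrand is bounded and continuous, so $I_k(v)\in X_{J,r}$. For $k=0$ the claim holds because $\Phi_0=c_\emptyset F$ acts as zero. Assume it for $k-1$. By \eqref{eq:Phirec}, for $G\in\D$,
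\[
I_k(\lambda_kv)(G)-I_k(v)(z_kG)=\left(\int_{\gamma^k}(\Phi_{k-1}v+\Theta_kv)\,d\lambda_1\cdots d\lambda_k\right)(G).
\]
The integral of $\Phi_{k-1}v$ vanishes by the claim for $k-1$. As a function of $\lambda_k$, the term $\Theta_kv$ is holomorphic in $L$ and extends continuously to $\overline L$. So its integral vanishes by Cauchy's theorem. Thus $I_k(v)(z_kG)=I_k(\lambda_kv)(G)$. Since $\lambda_kv\in\mathcal V$ and $|\lambda_k|\leq R$, iteration yields
\[
\left|I_k(v)(z_k^lz_J^\alpha G)\right|=\left|I_k(\lambda_k^lv)(z_J^\alpha G)\right|\leq C_vR^lr^{|\alpha|}\norm{G},\qquad l\in\N,\ \alpha\in\N^J.
\]
This means that $I_k(v)\in X_{J\cup\{k\},\max\{r,R\}}$. That space is trivial by the induction hypothesis on $J$, and \eqref{eq:identity} follows.

\emph{Step 2: the choice of $v$.} From now on, constants may depend on $r$, $\ell$, and $\delta$, but not on $R$ or $\lambda$. By Lemma \ref{l:ray}(c), there are numbers $\eta_R\to0$ such that $-\log|F(R\one,w)|\leq\eta_RR$ for $w\in D_{2r+3}^J$. By \eqref{eq:harnack} and \eqref{eq:kite1},
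\[
|F(\varphi(\lambda_1),\dots,\varphi(\lambda_m),w)|\geq e^{-32\eta_RRP(\lambda)},\qquad\lambda\in(L^*)^m,\ w\in D_{2r+3}^J .
\]
Lemma \ref{l:inversion} shows that $F_{[m]}(\lambda)$ acts invertibly on $X_{J,r}$ and that, for all large $R$, the inverse operator satisfies
\begin{equation}\label{eq:invbound}
\norm{F_{[m]}(\lambda)^{-1}}\leq C\exp\left(\frac{\delta R}{12n}P(\lambda)\right).
\end{equation}
This inverse is continuous in $\lambda$ and holomorphic on $L$ in each variable. We put
\[
v(\lambda)=\Big(\prod_{j=1}^mg_R(\lambda_j)\Big)F_{[m]}(\lambda)^{-1}\ell,\qquad\text{where}\quad g_R(\mu)=\frac{e^{-\delta\psi(\mu)}}{(2+\mu)^2}.
\]
Since $y_+\geq y/(3n)$ for real $y$, inequality \eqref{eq:kite1} gives
\[
\re\psi(\lambda_j)\geq R\left(\frac1{6np(\lambda_j)}-\frac1{3n}\right)-7 .
\]
Together with \eqref{eq:invbound}, this shows that $v\in\mathcal V$. If at least one $\lambda_j$ lies on $\gamma_+$, we use \eqref{eq:kite2} for that coordinate and obtain $\sum_j\re\psi(\lambda_j)\geq RP(\lambda)/(6n)-7n$. In view of \eqref{eq:Phibound} and $P\geq1/2$, there is $c>0$ such that
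\begin{equation}\label{eq:small}
\norm{\Phi_m(\lambda)v(\lambda)}_{J,r}\leq CP(\lambda)^{n(s+1)}\exp\left(-\frac{\delta R}{12n}P(\lambda)\right)\leq C'e^{-cR},\qquad\lambda\in\gamma^m\setminus\gamma_-^m .
\end{equation}

\emph{Step 3: the limit $R\to\infty$.} On $\gamma_-^m$, Lemma \ref{l:kernel}(b) gives $\Phi_m=F_{[m]}\prod_{j\leq m}(\lambda_j-z_j)^{-1}$. The length of $\gamma$ is $O(R)$. So \eqref{eq:identity} with $k=m$ and \eqref{eq:small} imply
\begin{equation}\label{eq:main}
\Big(\prod_{j=1}^mQ_R(z_j)\Big)\ell\to0,\qquad\text{where}\quad Q_R(z_j)=\frac1{2\pi i}\int_{\gamma_-}\frac{g_R(\mu)}{\mu-z_j}\,d\mu .
\end{equation}
Parametrize $\gamma_-$ by $\mu=-1+|\tau|/R+i\tau$, $|\tau|<R$. By \eqref{eq:resolvent} and Lemma \ref{l:kite}, the norm in $\A$ of the last integrand is at most
\[
\frac{C}{1+\tau^2}\,p(\mu)^{-s-1}\exp\left(-\delta\Big(\frac1{2p(\mu)}-1\Big)_+\right)\leq\frac{C'}{1+\tau^2}.
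\]
For fixed $\tau$, we have $\mu\to-1+i\tau$ and $\psi(\mu)-4\mu\to0$. By dominated convergence and Cauchy's formula,
\[
Q_R(z_j)\to\frac1{2\pi i}\int_{-1+i\infty}^{-1-i\infty}\frac{e^{-4\delta\mu}}{(2+\mu)^2}\,\frac{d\mu}{\mu-z_j}=\frac{e^{-4\delta z_j}}{(2+z_j)^2}\qquad\text{in }\A .
\]
Let $G\in\D$ and evaluate \eqref{eq:main} at $G\prod_{j\leq m}(2+z_j)^2$. We get $\ell(e^{-4\delta(z_1+\dots+z_m)}G)=0$. Here $\delta>0$ is arbitrary, and $e^{-4\delta(z_1+\dots+z_m)}G\to G$ in $\A_0$ as $\delta\to0$. Hence $\ell(G)=0$. Since $\D$ is dense, $\ell=0$, and the induction is complete.
\end{proof}

\section{The Tauberian theorem}\label{s:taub}

Theorem \ref{t:W} identifies the kernels for which a Tauberian theorem of Wiener type holds on $\Gamma$. As in \cite[Corollary 3.2]{N-V}, the Tauberian condition is boundedness. We write $\sss_\Gamma$ for the space of Schwartz functions on $\R^n$ with support in $\Gamma$.

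\begin{theorem}\label{t:taub}
In each of the following situations, conditions {\rm(i)} and {\rm(ii)} of Theorem \ref{t:W} are necessary and sufficient for $f$ to have the stated property.
\begin{enumerate}[(a)]
\item Let $f\in L^1_{s+\varepsilon}(\Gamma)$. Whenever $(g_k)$ is a sequence of measurable functions on $\Gamma$ with $|g_k(t)|\leq C(1+|t|)^s$, and
\[
\lim_{k\to\infty}\int_\Gamma g_k(x+t)f(t)\,dt
\]
exists for every $x\in\Gamma$, the sequence $\int_\Gamma g_k\theta$ converges for every $\theta\in L^1_s(\Gamma)$.
\item Let $f\in\sss_\Gamma$. Whenever $(g_k)$ is a bounded sequence in $\sss'(\R^n)$, and $\langle g_k,f(\cdot-x)\rangle$ converges for every $x\in\Gamma$, the sequence $\langle g_k,\theta\rangle$ converges for every $\theta\in\sss_\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (i) or (ii) fails. By Theorem \ref{t:W}, some non-zero function $g=O((1+|t|)^s)$ on $\Gamma$ annihilates all $f(\cdot-x)$, $x\in\Gamma$; in (b) we take $s=0$. The sequence $g_k=(-1)^kg$ then violates the stated property.

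Assume now (i) and (ii). The sequences in question are equicontinuous, so it is enough to know that the translates of $f$ span a dense subspace of $L^1_s(\Gamma)$, respectively of $\sss_\Gamma$. The first assertion is Theorem \ref{t:W}. For the second, let $g\in\sss'(\R^n)$ annihilate these translates, and let $\theta\in\sss_\Gamma$ have compact support. The function $\phi(x)=\langle g,\theta(\cdot-x)\rangle$ is continuous and is $O((1+|x|)^s)$ for some $s$. For $x\in\Gamma$,
\[
\int_\Gamma\phi(x+t)f(t)\,dt=\langle g,(f\ast\theta)(\cdot-x)\rangle=\int_\Gamma\theta(t)\langle g,f(\cdot-x-t)\rangle\,dt=0 .
\]
By Theorem \ref{t:W}, $\phi=0$ on $\Gamma$. In particular $\langle g,\theta\rangle=0$. Such $\theta$ are dense in $\sss_\Gamma$, and the Hahn-Banach theorem finishes the proof.
\end{proof}

For instance, (b) applies to $g_k=g(\lambda_k\,\cdot)/\rho(\lambda_k)$ with $\lambda_k\to\infty$. It then gives a test, based on a single kernel, for the quasiasymptotic behavior of a quasiasymptotically bounded distribution $g$ in the interior of $\Gamma$.

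\section{Sharpening the criterion for kernels of Gelfand-Shilov decay}\label{s:GS}

If $f$ decays fast enough, condition (ii) needs to be checked only for $S=[n]$. Nyman's theorem then holds in $n$ variables exactly as it reads in one.

\begin{theorem}\label{t:carleman}
Suppose that the moments $\mu_k=\int_\Gamma|t|^k|f(t)|\,dt$, $k\in\N$, are finite and that
\begin{equation}\label{eq:carleman}
\sum_{k=1}^\infty\mu_k^{-1/(2k)}=\infty .
\end{equation}
Let $s\geq0$. Then $f$ is cyclic in $L^1_s(\Gamma)$ if and only if $\widehat f$ is zero-free and $0\in\supp f$.
\end{theorem}

Condition \eqref{eq:carleman} holds if $f(t)=O(e^{-c|t|^{1/2}})$ for some $c>0$. In the notation of \cite{N-V}, it therefore holds for all elements of $\sss^{\{M_p\}}_{\{p!^2\}}(\R^n)$ supported in $\Gamma$.

The proof uses two classical results. The first is the Ahlfors-Heins theorem \cite{A-H}, in the following form. If $g\in L^1[0,\infty)$ is non-zero and $a=\min\supp g$, then $R^{-1}\log|\widehat g(R\zeta)|\to-a\re\zeta$ as $R\to\infty$, for almost every $\zeta\in\Pi$. The second is Carleman's criterion \cite[Chapter I]{S-T}. A positive measure on $[0,\infty)$ whose moments satisfy \eqref{eq:carleman} is the only positive measure on $[0,\infty)$ with those moments.

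\begin{proof}[Proof of Theorem \ref{t:carleman}]
Let $F=\widehat f$ be zero-free, with $\norm{f}_{L^1}\leq1$, and suppose that $0\notin\supp f_{S,\xi}$ for some $S\neq[n]$. By Theorem \ref{t:W}, it is enough to deduce that $0\notin\supp f$. Multiplying $f$ by $e^{-i\xi\cdot t}$, we may assume that $\xi=0$.

Let $g\in L^1([0,\infty)^2)$ be the density of the image of $f(t)dt$ under the map $t\mapsto(\one_S\cdot t,\one_{S^c}\cdot t)$. Then $\widehat g(z,w)=F(z\one_S+w\one_{S^c})$. Put
\[
g_k(x)=\int_0^\infty y^kg(x,y)\,dy,\qquad a_k=\inf\supp g_k\in[0,\infty].
\]
Our assumptions give $0<a_0<\infty$. We claim that $a_k\geq a_0$ for all $k$.

For every $l$, Taylor's formula yields
\[
\widehat g(z,w)=\sum_{k<l}\frac{(-w)^k}{k!}\,\widehat{g_k}(z)+O(w^l),\qquad w>0,
\]
uniformly for $z\in\Pi$. Consider the non-negative harmonic functions
\[
u_R(\zeta)=-R^{-1}\log|\widehat g(R\zeta,e^{-R})|,\qquad\zeta\in\Pi .
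\]
For almost every $\zeta$, the Ahlfors-Heins limit holds for all non-zero $g_k$, and the finite numbers among $a_k\re\zeta+k$, $k\in\N$, are distinct. For such $\zeta$ and $l>a_0\re\zeta$, one term of the Taylor sum dominates all the others and the remainder. Therefore
\[
u_R(\zeta)\to u_\infty(\zeta):=\min_{k}\,(a_k\re\zeta+k)\qquad\text{for almost every }\zeta\in\Pi .
\]
By Harnack's inequality, a subsequence of $(u_R)$ converges locally uniformly. So the continuous function $u_\infty$ is harmonic. It equals $a_0\re\zeta$ for $\re\zeta<1/a_0$, and hence on all of $\Pi$. Letting $\re\zeta\to\infty$ proves the claim.

Now let $\theta$ be a bounded measurable function supported in $[0,a_0]$. By the claim, all moments of $G(y)=\int\theta(x)g(x,y)\,dx$ vanish, while $\int y^k|G(y)|dy\leq Cn^k\mu_k$. Carleman's criterion, applied to the positive and negative parts of $\re G$ and of $\im G$, gives $G=0$. Thus $g(x,y)=0$ almost everywhere for $x<a_0$, and $|F(R\one)|=|\widehat g(R,R)|\leq e^{-a_0R}$. By Lemma \ref{l:ray}(b), $0\notin\supp f$.
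\end{proof}

Our last result shows that the exponent $1/2$ cannot be lowered when $n\geq2$. In fact, for any smaller exponent, none of the $2^n-1$ sets $S$ can be omitted from (ii).

\begin{theorem}\label{t:sharp}
Let $0<\beta<1/2$ and let $S\subseteq[n]$ be non-empty. There is $f\in\sss_\Gamma$ with $f(t)=O(e^{-c|t|^\beta})$ for some $c>0$, such that $\widehat f$ is zero-free and condition {\rm(ii)} holds for every non-empty $S'\neq S$ but fails for $S$.
\end{theorem}

\begin{proof}
All powers below are principal values. Put $b=2\beta<1$ and $\sigma(\zeta)=(1+\zeta)^b$, so that $\re\sigma(\zeta)\geq\cos(\pi b/2)|1+\zeta|^b$ for $\re\zeta>-1$. Define
\[
Y=\sum_{j\in S}\frac1{z_j+\sigma(z_j)},\qquad Y'=Y+\sum_{j\notin S}z_j,\qquad h=Y^{-1/2}(Y')^{-1/2},
\]
and $F=\exp\big(-h-\sum_{j=1}^n\sigma(z_j)\big)$. Wherever $\re Y$ and $\re Y'$ are positive, we have $\re h>0$. This is the case on $\cPi^n$. So $F$ is zero-free, belongs to $\UU$, and is $O(e^{-c|z|^b})$. By the Paley-Wiener theorem, $F=\widehat f$ with $f$ supported in $\Gamma$.

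There are $c_1,c_2>0$ such that $\re Y\geq c_1(1+|\xi|)^{b-2}$ on the polydisc of radius $c_2$ about any point $i\xi\in i\R^n$. Hence, for a small $c_3>0$, the function $F$ is holomorphic and $O(e^{-c|\xi|^b})$ on the polydisc of radius $c_3(1+|\xi|)^{b-2}$ about $i\xi$. Cauchy's inequalities give, for $|\alpha|=k$,
\[
|\partial^\alpha F(i\xi)|\leq C^{k+1}k!\,(1+|\xi|)^{(2-b)k}e^{-c|\xi|^b}.
\]
Thus $f\in\sss_\Gamma$. Integrating in $\xi$, we obtain
\[
|t^\alpha f(t)|\leq C_1^{k+1}k!^{1+(2-b)/b}=C_1^{k+1}k!^{1/\beta},
\]
which is the required decay.

It remains to examine $h$ on the rays $i\xi+R\one_{S'}$ as $R\to\infty$. If $S\not\subseteq S'$, then $\re Y$ and $\re Y'$ stay bounded away from zero, so $h$ is bounded. If $S\subsetneq S'$, then $Y\sim|S|/R$ and $|Y'|\geq R$, so $h$ is again bounded. If $S'=S$ and $\xi=0$, then $h=1/Y\sim R/|S|$. As $\sum_j\sigma(z_j)=O(R^b)$ on each ray, \eqref{eq:ray} holds for all $S'\neq S$ and fails for $S$. Lemma \ref{l:ray}(b) completes the proof.
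\end{proof}

\end{document}
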